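\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}\newcommand{\EE}{\mathscr E}\newcommand{\QQ}{\mathscr Q}
\newcommand{\e}{\mathrm e}\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}
\newcommand{\vv}{\varepsilon}\newcommand{\be}{\mathbf e}
\newcommand{\Var}{\operatorname{Var}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\mathrm{osc}}\newcommand{\loc}{\mathrm{loc}}\newcommand{\Kac}{\mathrm{Kac}}

\title{\bf Weak Poincar\'e Inequalities and Kac's Problem for a Spatially Inhomogeneous Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We estimate the convergence to equilibrium of $N$ particles which move freely on the three-dimensional torus and collide at random, conserving momentum and energy, when they are within distance $\vv$. Hard sphere collision rates are allowed. Exponential convergence in $L^2$ fails for this system. We prove that it holds up to a remainder of order $\exp(-cN^{1/5})$, at a rate independent of $N$ and of $\vv\ge N^{-1/7}$. This gives a spatially inhomogeneous counterpart of Kac's spectral gap conjecture, uniform in the Boltzmann limit. The dependence of the rate on the collision frequency is sharp.
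\end{abstract}
\noindent AMS subject classification: 82C40, 60J25, 47D07.\\
Keywords: Kac model, Boltzmann equation, hypocoercivity, weak Poincar\'e inequality.

\section{Introduction}

Let $\sigma_N$ be the uniform probability measure on the sphere
$$\Sigma_N:=\Big\{v\in(\R^3)^N:\ \sum_i v_i=0,\ \sum_i|v_i|^2=3N\Big\}.$$
A collision of particles $i$ and $j$ keeps $v_i+v_j$, $|v_i-v_j|$ and all other velocities, and changes the direction of $v_i-v_j$. We call the set of possible outcomes a collision sphere, and let $Q_{ij}f$ be the uniform average of $f$ over it. Kac \cite{Kac} modelled a gas by random binary collisions and conjectured that the spectral gap stays bounded below as $N\to\infty$. For the above collisions this is the Poincar\'e inequality
\begin{equation}\label{KAC}
\lambda_0\Var_{\sigma_N}(f)\le\frac1N\sum_{i<j}\sigma_N(|f-Q_{ij}f|^2),\quad N\ge4,\ f\in L^2(\sigma_N),
\end{equation}
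with $\lambda_0>0$ independent of $N$. The conjecture was proved for Kac's scalar model by Janvresse \cite{J}. Inequality \eqref{KAC} is due to Carlen, Carvalho and Loss \cite{CCL}; see also \cite{CGL,Cap}. Hard sphere rates were treated in \cite{CCL2}, and relaxation in other distances, uniformly in $N$, in \cite{MM}.

In all these results the particles have no positions. Once free transport is included, collisions alone do not determine the equilibrium. For the Boltzmann equation on a torus, exponential convergence near equilibrium goes back to Ukai \cite{U} and is a basic example of hypocoercivity \cite{MN,DMS}. To our knowledge the corresponding question for the $N$-particle system has remained open. Dimension-free hypocoercive estimates are known for Langevin dynamics, see \cite{GLWZ} and recently \cite{BDL}, but there every velocity is coupled to a heat bath, so that momentum and energy are not conserved. Derivations of kinetic equations such as \cite{GM,BGSS} control marginals or fluctuation fields on bounded or slowly growing time intervals.

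We answer the question for the standard stochastic model of a Boltzmann gas, see e.g.\ \cite{Cer,GM}. Let $\T^3=\R^3/\Z^3$, let $w_\vv(y):=\frac3{4\pi\vv^3}1_{\{|y|\le\vv\}}$ on $\T^3$, and let $\dd\omega$ be the uniform probability measure on $\mathbb S^2$. Let $R_{ij}^\omega$ be the collision
$$v_i\mapsto v_i-((v_i-v_j)\cdot\omega)\,\omega,\qquad v_j\mapsto v_j+((v_i-v_j)\cdot\omega)\,\omega,$$
which leaves all positions and all other velocities unchanged. For a collision frequency $\alpha>0$, consider the generator $L=\alpha S-A$, where
\begin{equation}\label{GEN}
\begin{split}
Af&:=-\sum_iv_i\cdot\nabla_{x_i}f,\\
Sf&:=\frac1N\sum_{i<j}w_\vv(x_i-x_j)\int_{\mathbb S^2}B(v_i-v_j,\omega)\big(f\circ R_{ij}^\omega-f\big)\,\dd\omega .
\end{split}
\end{equation}
Since $\sum_iv_i=0$, the sum of the positions is conserved too. We therefore work on $X_N\times\Sigma_N$, where $X_N:=\{x\in(\T^3)^N:\sum_ix_i=0\}$. The product $\mu$ of the Haar probability measure and $\sigma_N$ is invariant for the Markov semigroup $P_t=\e^{tL}$. The formal limit as $N\to\infty$ and $\vv\to0$ is the Boltzmann equation with kernel $B$ and Knudsen number $1/\alpha$. Our assumption is the following.

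\begin{enumerate}
\item[$(H)$] $B(g,\omega)$ is a measurable function of $|g|$ and $|g\cdot\omega|$, and for some $\kappa\ge1$,
$$\kappa^{-1}(1\wedge|g\cdot\omega|)\le B(g,\omega)\le\kappa(1+|g|).$$
Moreover, $N^{-1/7}\le\vv\le\frac14$ and $0<\alpha\le N$.
\end{enumerate}

It covers hard spheres, $B=|g\cdot\omega|$, and the Maxwellian kernel $B=1$. Let $\|f\|_\osc$ be the essential oscillation of $f$, and put
$$\xi(t):=\sup_{\|f\|_\osc\le1}\Var_\mu(P_tf),\qquad s=s(t):=\frac t{\alpha+\alpha^{-1}}.$$

\begin{thm}\label{T1}
Assume $(H)$. There are constants $c_1,c_2,c_3>0$, depending only on $\kappa$, such that the following assertions hold.
\begin{enumerate}
\item[$(1)$] For all $t\ge0$ and $f\in L^\infty(\mu)$,
\begin{equation}\label{MAIN}
\Var_\mu(P_tf)\le c_1\e^{-c_2s}\Var_\mu(f)+c_1\e^{-c_2N^{1/5}}(1+s)^{-1/9}\|f\|_\osc^2.
\end{equation}
\item[$(2)$] If $\alpha\le N^{2/7}$, then $\xi(t)\ge c_3$ whenever $s\le c_3$.
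\item[$(3)$] For some $c(N)>0$ we have $\xi(t)\ge c(N)(1+t)^{-(3N-4)}$ for all $t\ge0$.
\end{enumerate}
\end{thm}

\paragraph{Remark 1.1.} (1) By assertion (3), the literal analogue of Kac's conjecture is false, and a remainder which decays only polynomially in time is unavoidable. By (1) and (2), for large $N$ and $\alpha\le N^{2/7}$ the relaxation time has the exact order $\alpha+\alpha^{-1}$. For large $\alpha$ this is the diffusive scale: a box of side $\alpha$ mean free paths relaxes in $\alpha^2$ mean free times.

(2) The starting point is the idea of Grothaus and Wang \cite{GW}, which builds on \cite{RW,DMS}. One asks only for weak inequalities for the symmetric and antisymmetric parts of $L$, with a remainder that does not increase along $P_t$. Here the remainder pays for atypical configurations. Their theorem does not give \eqref{MAIN} directly, because collisions almost conserve the local momentum and energy, so that comparing $S$ with the form in \eqref{KAC} loses a factor $\vv^2$. We use this comparison only to show that a slowly decaying function is essentially a sum of terms involving few positions each. On such terms the problem reduces to the linearized Boltzmann operator, with no loss in $\vv$. That Kac's generator acts in this way on functions of few particles is a classical idea, see \cite{Gr}.

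(3) We do not claim that the exponents $\frac17,\frac15,\frac19$ are optimal. Ranges $\vv<N^{-1/7}$ and deterministic collisions are not covered.

\paragraph{Example 1.1.} Assume $(H)$ and let $\rho_N(s):=\e^{-c_2N^{1/5}/4}(1+s)^{-1/18}$. The constant $c$ below depends only on $\kappa$.

\smallskip\noindent{\bf (A)} Start the gas from $\mu$ conditioned on an arbitrary event of probability $p\ge\e^{-c_2N^{1/5}/4}$. Then the total variation distance between the $N$-particle law at time $t$ and $\mu$ is at most $c\,(p^{-1/2}\e^{-c_2s/2}+\rho_N(s))$.

\smallskip\noindent{\bf (B)} For measurable $\varphi:\T^3\times\R^3\to[-1,1]$ let $Z_\varphi:=N^{-1/2}\sum_i\varphi(x_i,v_i)$. The equilibrium correlations of these fluctuation fields satisfy
$$|\mathrm{Cov}_\mu(Z_\varphi,P_tZ_\psi)|\le c\,(\e^{-c_2s/2}+\rho_N(s)),\quad t\ge0.$$

\medskip
Section 2 contains a weak hypocoercivity theorem suited to generators with many local terms. In Section 3 we verify its hypotheses for \eqref{GEN} and deduce Theorem \ref{T1} and Example 1.1.

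\section{A general framework}

Let $U_t=\e^{-tA}$, $t\in\R$, be a strongly continuous group of isometries on a real Hilbert space $(\HH,\langle\cdot,\cdot\rangle,\|\cdot\|)$. Let $S\le0$ be bounded and self-adjoint, let $\alpha>0$, and set $P_t:=\e^{t(\alpha S-A)}$ and $\EE(f):=-\langle Sf,f\rangle$. For every $f\in\HH$,
\begin{equation}\label{EN}
P_tf=U_tf+\alpha\int_0^tU_{t-u}SP_uf\,\dd u,\qquad \|f\|^2-\|P_tf\|^2=2\alpha\int_0^t\EE(P_uf)\,\dd u.
\end{equation}
As in \cite{GW}, we fix a functional $\Psi:\HH\to[0,\infty]$ with $\Psi(P_tf)\le\Psi(f)$. In our application $\|S\|$ grows with $N$, so we need an estimate in which this norm does not appear.

\subsection{Main result}

Let $(q_a)$ be a finite family of bounded operators on $\HH$, and let $\QQ(f):=\sum_a\|q_af\|^2$. We make the following assumptions, with constants $K\ge1$ and $r>0$, for all $f\in\HH$ and $u\in[0,1]$.

\begin{enumerate}
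\item[$(H1)$] For each $a$ we have $S=S_a+S_a'$, where $S_a'\le0$ is bounded and self-adjoint, and $q_a$ commutes with $U_{-u}S_a'U_u$.
\item[$(H2)$] $\QQ(f)\le K\EE(f)+r\Psi(f)$.
\item[$(H3)$] $\sum_a\|q_aU_{-u}S_af\|^2\le K\EE(f)+r\Psi(f)$.
\item[$(H4)$] $\|f\|^2\le K\big(\EE(f)+\QQ(U_{-1}f)\big)+r\Psi(f)$.
\end{enumerate}

Conditions $(H2)$ and $(H4)$ play the roles of the weak Poincar\'e inequalities for $S$ and $A$ in \cite{GW}. Conditions $(H1)$ and $(H3)$ replace the bounds on the auxiliary operator used there.

\begin{thm}\label{T2}
Assume $(H1)$--$(H4)$. Then for all $t\ge0$ and $f\in\HH$,
$$\|P_tf\|^2\le2\exp\Big[-\frac t{4K^2(\alpha+\alpha^{-1})}\Big]\|f\|^2+3K(1+\alpha^2)\,r\,\Psi(f).$$
\end{thm}

\subsection{Preparations}

The first lemma is a continuous time version of the argument behind the detectability lemma for products of projections \cite{AALV,AAV}.

\begin{lem}\label{L1}
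Under $(H1)$, for every $a$ and $f\in\HH$,
$$\|q_aU_{-1}P_1f\|\le\|q_af\|+\alpha\int_0^1\|q_aU_{-u}S_aP_uf\|\,\dd u.$$
\end{lem}

\begin{proof}
By \eqref{EN} and $(H1)$, the function $h_u:=q_aU_{-u}P_uf$ is continuously differentiable, with
$$h_u'=\alpha\,U_{-u}S_a'U_uh_u+\alpha\,q_aU_{-u}S_aP_uf.$$
Since $U_{-u}S_a'U_u\le0$, we get $\frac12\frac{\dd}{\dd u}\|h_u\|^2\le\alpha\|h_u\|\,\|q_aU_{-u}S_aP_uf\|$, and the assertion follows.
\end{proof}

The second lemma is Haraux's comparison of damped and free motion \cite{Har}. It involves $\|S\|$ and will be used only for the polynomial factor in \eqref{MAIN}.

\begin{lem}\label{L2}
For all $\tau>0$ and $f\in\HH$,
$$\int_0^\tau\EE(U_uf)\,\dd u\le\big(\alpha^{-1}+\alpha\tau^2\|S\|^2\big)\big(\|f\|^2-\|P_\tau f\|^2\big).$$
\end{lem}

\begin{proof}
Let $I:=\int_0^\tau\EE(P_uf)\,\dd u$. From \eqref{EN} and $\|Sh\|^2\le\|S\|\EE(h)$ we get $\|P_uf-U_uf\|^2\le\alpha^2\tau\|S\|I$ for $u\le\tau$. Hence $\EE(U_uf)\le2\EE(P_uf)+2\alpha^2\tau\|S\|^2I$. Integrate in $u$ and use \eqref{EN} again.
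\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\begin{proof}
Let $\Psi(f)<\infty$ and $I:=\int_0^2\EE(P_uf)\,\dd u$. There is $t_0\in[0,1]$ such that $\EE(P_{t_0}f)+\EE(P_{t_0+1}f)\le I$. Applying Lemma \ref{L1} to $P_{t_0}f$, and then $(H2)$ and $(H3)$, we obtain
$$\QQ(U_{-1}P_{t_0+1}f)\le2(1+\alpha^2)\big(KI+r\Psi(f)\big).$$
So $(H4)$ gives
$$\|P_2f\|^2\le\|P_{t_0+1}f\|^2\le3K(1+\alpha^2)\big(KI+r\Psi(f)\big).$$
Put $\Lambda:=\frac32K^2(\alpha+\alpha^{-1})\ge3$ and $r':=3K(1+\alpha^2)r$. By \eqref{EN}, the last inequality reads
$$\|P_2f\|^2\le\frac\Lambda{1+\Lambda}\|f\|^2+\frac{r'}{1+\Lambda}\Psi(f).$$
Since $\Psi(P_tf)\le\Psi(f)$, iteration yields $\|P_{2n}f\|^2\le(\frac\Lambda{1+\Lambda})^n\|f\|^2+r'\Psi(f)$. Take $n=\lfloor t/2\rfloor$. Then $(\frac\Lambda{1+\Lambda})^n\le\frac43\e^{-t/(2+2\Lambda)}$, and $2+2\Lambda\le4K^2(\alpha+\alpha^{-1})$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

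We take $\HH:=\{f\in L^2(\mu):\mu(f)=0\}$, $U_tf(x,v):=f(x+tv,v)$ and $\Psi(f):=\|f\|_\osc^2$. Then $\Psi(P_tf)\le\Psi(f)$ by the Markov property, and $\|f\|_\infty^2\le\Psi(f)$ on $\HH$. Each $R_{ij}^\omega$ is an involution preserving $\mu$ and the collision rate. Hence $S$ is self-adjoint, with $\|S\|\le CN^3$, and
$$\EE(f)=\frac1{2N}\sum_{i<j}\mu\Big(w_\vv(x_i-x_j)\int B(v_i-v_j,\omega)\,\Delta_{ij}^\omega\,\dd\omega\Big),\qquad\Delta_{ij}^\omega:=|f\circ R_{ij}^\omega-f|^2.$$

Here and below, $C,c>0$ depend only on $\kappa$. We write $\delta_N$ for any quantity of the form $C\e^{-cN^{1/5}}$, and call an event negligible if its probability is at most $\delta_N$. Powers of $N$ are absorbed into $\delta_N$. All coefficients in our quadratic forms are bounded by powers of $N$. So a negligible event contributes at most $\delta_N\Psi(f)$, and in proving an inequality with this remainder we may assume that $N$ is large. Set
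$$V:=N^{1/10},\qquad m:=\lfloor N^{2/7}\rfloor,\qquad\chi_{ij}^\rho:=1_{\{|v_i|^2+|v_j|^2\le\rho^2\}}.$$

For $g\ne0$, the map which sends $\omega$ to the direction of $g-2(g\cdot\omega)\omega$ carries $2|g|^{-1}|g\cdot\omega|\,\dd\omega$ to the uniform measure. Therefore, if $W\ge0$ is constant on the collision spheres of $(i,j)$, then
\begin{equation}\label{CV}
\mu\big(W|f-Q_{ij}f|^2\big)=\mu\Big(W\int\frac{|(v_i-v_j)\cdot\omega|}{|v_i-v_j|}\,\Delta_{ij}^\omega\,\dd\omega\Big).
\end{equation}

We first describe typical configurations. Let $\gamma$ be the standard Gaussian measure on $\R^3$, and divide $\T^3$ into $M^3$ equal cubes, where $M:=\lceil5/\vv\rceil$.

\begin{lem}\label{L3}
Each of the following holds outside a negligible event.
\begin{enumerate}
\item[$(a)$] For all $i$, $|v_i|\le V/2$ and $\nu_i:=\frac1N\sum_{l\ne i}w_\vv(x_i-x_l)(1+|v_l|)\le C$.
\item[$(b)$] For all $i$, at most $N/4$ indices $j$ satisfy $|v_i-v_j|<\frac1{20}$.
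\item[$(c)$] Every cube contains between $N/(2M^3)$ and $2N/M^3$ particles.
\item[$(d)$] For given $\omega$ and $i\ne j$, at least $cN\vv^3$ indices $l$ satisfy
$$|x_l-x_i|\le\vv/2,\qquad|(v_l-v_i)\cdot\omega|\wedge|(v_l-v_j)\cdot\omega|\ge\tfrac1{20}.$$
\end{enumerate}
Moreover, for large $N$ and $p\le m+1$, the density of $(v_1,\dots,v_p)$ with respect to $\gamma^{\otimes p}$ lies in $[\frac12,2]$ on the set $\{\max_{l\le p}|v_l|\le2V\}$.
\end{lem}

\begin{proof}
Write $v_i=(G_i-\bar G)/\varrho$, where the $G_i$ are independent with law $\gamma$, $\bar G$ is their mean, and $\varrho^2=\frac1{3N}\sum_i|G_i-\bar G|^2$. Outside an event of probability $C\e^{-cN}$ we have $|\bar G|\le1$ and $\frac12\le\varrho\le2$, and hence
$$|v_i|\le2|G_i|+2,\qquad|(v_i-v_j)\cdot\omega|\ge\tfrac12|(G_i-G_j)\cdot\omega|.$$
The bound on $|v_i|$ follows from the Gaussian tail.

Any $N-1$ positions are independent and uniform. Condition on the positions and Gaussian vectors of the at most two distinguished particles, and split the others into two halves. The remaining claims in $(a)$--$(d)$ then follow from Chernoff bounds for sums of independent variables. For $(a)$ these are $Y_l=1_{\{|x_l-x_i|\le\vv\}}(3+2|G_l|)$, which satisfy $\mathbb E\e^{Y_l}\le1+C\vv^3$. For $(b)$--$(d)$ they are indicators, and we use $\mathbb P(|G_l\cdot\omega-b|<\frac1{10})\le\frac1{10}$ for all $b\in\R$. The failure probabilities are at most $C\e^{-cN\vv^3}$, and $N\vv^3\ge N^{4/7}$.

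Finally, by the formula for orthogonal projections of the uniform measure on a sphere, $(v_1,\dots,v_p)$ has Lebesgue density proportional to
$$\Big(1-\frac Y{3N}\Big)_+^{(3N-3p-5)/2},\qquad Y:=\sum_{l\le p}|v_l|^2+\frac1{N-p}\Big|\sum_{l\le p}v_l\Big|^2.$$
Since $mV^2=o(\sqrt N)$, on the given set this equals $(1+o(1))\exp(-\frac12\sum_{l\le p}|v_l|^2)$, uniformly. The set has mass $1-o(1)$ under both measures, so the normalizing constants also agree up to a factor $1+o(1)$.
\end{proof}

Next we need a two-particle inequality. On the complex space $L^2(\gamma\otimes\gamma)$ write $Q=Q_{12}$, $\chi^\rho=\chi_{12}^\rho$ and $(\varphi\oplus\psi)(v_1,v_2):=\varphi(v_1)+\psi(v_2)$. All Gaussian $L^2$-norms are denoted by $\|\cdot\|_\gamma$. Let $\Pi$ be the orthogonal projection of $L^2(\gamma)$ onto the span $\mathscr I$ of $1$, the components of $v$, and $|v|^2$, and let $\Pi^\perp:=1-\Pi$. The linearized Boltzmann operator with isotropic Maxwellian kernel has a spectral gap (see \cite{Bob,BM}); that is, for some $\lambda_1>0$,
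\begin{equation}\label{LB}
\|(1-Q)(\varphi\oplus\varphi)\|_\gamma^2\ge\lambda_1\|\Pi^\perp\varphi\|_\gamma^2,\quad\varphi\in L^2(\gamma).
\end{equation}
For $\zeta\in\Z^3$ let $e_\zeta(v):=\e^{-2\pi\ii\zeta\cdot v}$, $v\in\R^3$.

\begin{lem}\label{L4}
There are universal constants $V_0\ge1$ and $c>0$ such that for all $\zeta\in\Z^3\setminus\{0\}$ and $\varphi,\psi\in L^2(\gamma)$,
$$\|(1-Q)(\varphi\oplus\psi)\|_\gamma^2+\|\chi^{V_0}(1-Q)(e_\zeta\varphi\oplus e_\zeta\psi)\|_\gamma^2\ge c\big(\|\varphi\|_\gamma^2+\|\psi\|_\gamma^2\big).$$
\end{lem}

\begin{proof}
Let $\varphi_\pm:=(\varphi\pm\psi)/2$. Under the exchange of $v_1$ and $v_2$, the even and odd parts of $\varphi\oplus\psi$ are $\varphi_+\oplus\varphi_+$ and $\varphi_-\oplus(-\varphi_-)$. The operator $Q$ preserves even functions and annihilates odd ones. So \eqref{LB} gives
\begin{equation}\label{LB2}
\begin{split}
\|(1-Q)(\varphi\oplus\psi)\|_\gamma^2&\ge\lambda_1\|\Pi^\perp\varphi_+\|_\gamma^2+2\Var_\gamma(\varphi_-)\\
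&\ge c\big(\|\Pi^\perp\varphi\|_\gamma^2+\|\Pi^\perp\psi\|_\gamma^2\big).
\end{split}
\end{equation}

If $0\ne\varphi\in\mathscr I$ and $\zeta\ne0$, then $e_\zeta\varphi$ is not a polynomial. Also, $\|\Pi e_\zeta\Pi\|\to0$ as $|\zeta|\to\infty$ by the Riemann--Lebesgue lemma. Since $\mathscr I$ is finite-dimensional, it follows that $\|\Pi^\perp(e_\zeta\varphi)\|_\gamma\ge c\|\varphi\|_\gamma$ on $\mathscr I$, uniformly in $\zeta\in\Z^3\setminus\{0\}$. For $\varphi,\psi\in\mathscr I$ we also have
$$\|(1-\chi^\rho)(1-Q)(e_\zeta\varphi\oplus e_\zeta\psi)\|_\gamma\le\|(1-\chi^\rho)(|\varphi|\oplus|\psi|)\|_\gamma\le o(1)\big(\|\varphi\|_\gamma+\|\psi\|_\gamma\big)$$
as $\rho\to\infty$. Combining these facts with \eqref{LB2}, we find $V_0$ such that for arbitrary $\varphi,\psi$,
\begin{align*}
\|\Pi\varphi\|_\gamma+\|\Pi\psi\|_\gamma&\le C\|\chi^{V_0}(1-Q)(e_\zeta\Pi\varphi\oplus e_\zeta\Pi\psi)\|_\gamma\\
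&\le C\|\chi^{V_0}(1-Q)(e_\zeta\varphi\oplus e_\zeta\psi)\|_\gamma+C\big(\|\Pi^\perp\varphi\|_\gamma+\|\Pi^\perp\psi\|_\gamma\big).
\end{align*}
Another application of \eqref{LB2} finishes the proof.
\end{proof}

For each pair $i<j$, the family $(q_a)$ contains the two operators
\begin{equation}\label{QA}
N^{-1/2}\,W(x_i-x_j)^{1/2}\chi_{ij}^\rho\,(1-Q_{ij}),\qquad(W,\rho)\in\big\{(w_{\vv/2},V_0),\ (N^{-2/7},V)\big\}.
\end{equation}
For both of them, $S_a=S^{ij}$ is the sum of those terms of $S$ in \eqref{GEN} whose pair meets $\{i,j\}$. We now check $(H1)$--$(H4)$ with $K=C$ and $r=\delta_N$.

\paragraph{Proof of $(H1)$:} The operator $S_a'$ is a sum of non-positive terms indexed by pairs $\{l,l'\}$ disjoint from $\{i,j\}$. After conjugation by $U_u$, such a term generates the jumps
$$(x,v)\mapsto(x+u(v'-v),v'),\qquad v'=R_{ll'}^\omega v.$$
These jumps change only particles $l$ and $l'$, at a rate which depends only on these two particles. The operators \eqref{QA} involve only particles $i$ and $j$. So they commute with each conjugated term.

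\paragraph{Proof of $(H2)$:} Define
$$\EE_\loc(f):=\frac1N\sum_{i<j}\mu\big(w_{\vv/2}(x_i-x_j)|f-Q_{ij}f|^2\big),\qquad\EE_\Kac(f):=\frac1N\sum_{i<j}\|f-Q_{ij}f\|^2.$$
Since $N^{-2/7}\le\vv^2$, it is enough to prove
\begin{equation}\label{MIC}
\EE_\loc(f)+\vv^2\EE_\Kac(f)\le C\EE(f)+\delta_N\Psi(f).
\end{equation}
Fix $\omega$ and drop it from the notation. The map $R_{ij}$ exchanges the components $b_i:=v_i\cdot\omega$ and $b_j$ and changes nothing else. These maps thus generate a $\mu$-preserving action of the symmetric group, and we can compare along paths as in \cite{DS}.

We first remove the degeneracy of $B$. Let
$$\Delta_{ij}^*:=1_{\{|x_i-x_j|\le\vv,\ |b_i-b_j|\ge1/20\}}\Delta_{ij}.$$
Suppose that $|x_i-x_j|\le\vv/2$ and that $l$ is as in Lemma \ref{L3}$(d)$. We have $R_{ij}=R_{jl}\circ R_{ij}\circ R_{il}$, and each of these three steps exchanges the original value $b_l$ with one of the original values $b_i,b_j$. Hence
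$$\Delta_{ij}\le3\cdot1_{F_{ijl}}\big(\Delta_{il}^*+\Delta_{ij}^*\circ R_{il}+\Delta_{jl}^*\circ R_{ij}\circ R_{il}\big),$$
where $F_{ijl}$ is the event that $x_i,x_j,x_l$ are mutually within distance $\vv$. Sum over $i,j,l$ and integrate. The compositions disappear by invariance of $\mu$ and $F_{ijl}$. Outside negligible events, each pair with $|x_i-x_j|\le\vv/2$ is counted at least $cN\vv^3$ times on the left by $(d)$, and each pair at most $CN\vv^3$ times on the right by $(a)$. Therefore
\begin{equation}\label{M1}
\sum_{i<j}\mu\big(1_{\{|x_i-x_j|\le\vv/2\}}\Delta_{ij}\big)\le C\sum_{i<j}\mu(\Delta_{ij}^*)+\delta_N\Psi(f).
\end{equation}

We now pass to distant pairs. Fix $x$ satisfying Lemma \ref{L3}$(c)$, and put $d_{ij}:=\sigma_N(\Delta_{ij}(x,\cdot))$. For distinct $i_0,\dots,i_p$, the transposition $(i_0\,i_p)$ is a product of the $(i_{h-1}\,i_h)$, each used at most twice. So $d_{i_0i_p}\le4p\sum_{h=1}^pd_{i_{h-1}i_h}$.

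Join any two cubes by a self-avoiding path of face-adjacent cubes which adjusts the three coordinates in turn. These paths have length at most $3M$, and each face is crossed by at most $CM^4$ of them. Average the last inequality over the choice of one particle in each cube of the path. The populations of the cubes are comparable, and points in equal or adjacent cubes are within distance $\sqrt6/M\le\vv/2$. It follows that
\begin{equation}\label{M2}
\sum_{i<j}d_{ij}\le C\vv^{-5}\sum_{i<j}1_{\{|x_i-x_j|\le\vv/2\}}d_{ij}.
\end{equation}
Integrate \eqref{M2} in $x$, and both \eqref{M1} and \eqref{M2} in $\omega$. Since $B\ge(20\kappa)^{-1}$ where $\Delta_{ij}^*\ne0$, inequality \eqref{MIC} follows from \eqref{CV}.

\paragraph{Proof of $(H3)$:} Let
\begin{align*}
\beta_i&:=\frac1N\sum_{l\ne i}w_\vv(x_i-x_l)\int B(v_i-v_l,\omega)\,\dd\omega,\\
\Gamma_i&:=\frac1N\sum_{l\ne i}w_\vv(x_i-x_l)\int B(v_i-v_l,\omega)\,\Delta_{il}^\omega\,\dd\omega.
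\end{align*}
Then $\beta_i\le\kappa(1+|v_i|)\nu_i$ and $\sum_i\mu(\Gamma_i)=4\EE(f)$. By the Cauchy--Schwarz inequality, $|S^{ij}f|^2\le(\beta_i+\beta_j)(\Gamma_i+\Gamma_j)$. The weight in \eqref{QA} commutes with the projection $1-Q_{ij}$. So, with $W_{ij}:=W(x_i-x_j)$,
$$\|q_aU_{-u}S_af\|^2\le\frac1N\,\mu\big((U_uW_{ij})\,\chi_{ij}^\rho\,(\beta_i+\beta_j)(\Gamma_i+\Gamma_j)\big).$$
By Lemma \ref{L3}$(a)$ and the invariance of $\mu$ under free motion, outside a negligible event we have $\nu_i+U_u\nu_i\le C$ for all $i$. There, for both choices of $(W,\rho)$,
$$\chi_{ij}^\rho(\beta_i+\beta_j)\le C\rho,\qquad\frac\rho N\sum_{j\ne i}U_uW_{ij}\le C,$$
because $w_{\vv/2}\le8w_\vv$ and $VN^{-2/7}\le1$. Summing over $a$ gives $(H3)$.

\paragraph{Proof of $(H4)$:} Let $f\in\HH$ be bounded. In view of \eqref{MIC}, we have to show that $\|f\|^2\le CD$, where
$$D:=\EE_\loc(f)+N^{-2/7}\EE_\Kac(f)+\QQ(U_{-1}f)+\delta_N\Psi(f).$$
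The characters of $X_N$ are indexed by $k\in(\Z^3)^N$ modulo the constant vectors $(\zeta,\dots,\zeta)$. Write $f=\sum_kf_k(v)\e^{2\pi\ii k\cdot x}$. The coefficients of $U_{-1}f$ are then $\e^{-2\pi\ii k\cdot v}f_k$. Define the degree
$$n(k):=N-\max_{\zeta\in\Z^3}\#\{i:k_i=\zeta\}.$$
If $n(k)<N/2$, we use the unique representative with $n(k)$ non-zero entries, and let $\supp k$ be the set of their indices. We write $\zeta\be_i$ for the vector with $\zeta$ in place $i$ and zeros elsewhere.

\medskip\noindent\emph{Step 1: high degrees.} We claim that
\begin{equation}\label{DEG}
\sum_kn(k)\|f_k\|^2\le CmD.
\end{equation}
On a collision sphere of $(i,j)$, the inner product of the unit vectors $1$ and $\e^{2\pi\ii k\cdot v}$ has modulus $|\sin\theta|/\theta$, where $\theta=\pi|v_i-v_j|\,|k_i-k_j|$. The sum of the two associated rank-one projections thus has norm $1+|\sin\theta|/\theta$. Consequently, if $k_i\ne k_j$,
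$$\|(1-Q_{ij})f_k\|^2+\|(1-Q_{ij})(\e^{-2\pi\ii k\cdot v}f_k)\|^2\ge c\,\|1_{\{|v_i-v_j|\ge1/20\}}f_k\|^2.$$
Group the indices according to the value of $k_i$. Each of the $n(k)$ indices outside a fixed largest group lies in a group of size at most $N/2$. Hence, if $v$ satisfies Lemma \ref{L3}$(b)$, at least $n(k)N/8$ pairs have $k_i\ne k_j$ and $|v_i-v_j|\ge\frac1{20}$. Since $\sum_k|f_k(v)|^2\le\Psi(f)$, the other $v$ contribute at most $\delta_N\Psi(f)$. Therefore
$$\sum_kn(k)\|f_k\|^2\le C\big(\EE_\Kac(f)+\EE_\Kac(U_{-1}f)\big)+\delta_N\Psi(f).$$
By Lemma \ref{L3}$(a)$, $N^{-2/7}\EE_\Kac(U_{-1}f)\le\QQ(U_{-1}f)+\delta_N\Psi(f)$. This proves \eqref{DEG}.

\medskip\noindent\emph{Step 2: decoupling the low degrees.} Fix $i<j$. For $n(k)\le m$ with $k_i=k_j=0$, and for $\zeta\in\Z^3$, consider the closed span of the functions
$$h(v)\,\e^{2\pi\ii(k\cdot x+\zeta_1\cdot x_i+\zeta_2\cdot x_j)},\qquad\zeta_1+\zeta_2=\zeta.$$
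These spaces are mutually orthogonal, since $m+2<N/2$. They are invariant under the non-negative operator $w_{\vv/2}(x_i-x_j)(1-Q_{ij})$, and under its product with $\chi_{ij}^{V_0}$. So the quadratic forms of these two operators dominate the sums of their values on the components.

Put $y:=x_j-x_i$, which is uniform on $\T^3$. Up to the factor $\e^{2\pi\ii(k\cdot x+\zeta\cdot x_i)}$, the component of $f$ is the main term
$$f_k\quad(\zeta=0),\qquad\text{or}\qquad f_{k+\zeta\be_i}+\e^{2\pi\ii\zeta\cdot y}f_{k+\zeta\be_j}\quad(\zeta\ne0),$$
plus the terms with $\zeta_1\ne0$ and $\zeta_2\ne0$. We discard the latter by using $|a|^2\le2|a+b|^2+2|b|^2$ and $w_{\vv/2}\le C\vv^{-3}$. As $i,j,k,\zeta$ vary, a coefficient of degree $n\le m+2$ is discarded $\binom n2$ times. By \eqref{DEG}, the total cost is at most
$$\frac C{N\vv^3}\sum_{n(k)\le m+2}n(k)^2\|f_k\|^2\le\frac{Cm^2}{N\vv^3}\,D\le CD,$$
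where we used $\vv\ge N^{-1/7}$. The same argument applies to $U_{-1}f$, whose coefficients have the same norms. There the common factor $\e^{-2\pi\ii k\cdot v}$ commutes with $Q_{ij}$ and drops out.

To state the outcome, define on pairs of functions of $v$ the quadratic form
$$J_{ij}^\zeta(\varphi,\psi):=\|(1-Q_{ij})(\varphi+\psi)\|^2+\big\|\chi_{ij}^{V_0}(1-Q_{ij})\big(e_\zeta(v_i)\varphi+e_\zeta(v_j)\psi\big)\big\|^2.$$
It is at most $4(\|\varphi\|^2+\|\psi\|^2)$. Let $\sum'$ run over all $k$ with $n(k)\le m$ and all $i<j$ outside $\supp k$. We have shown that
\begin{gather}
\frac1N{\sum}'\,\|(1-Q_{ij})f_k\|^2\le CD,\label{A}\\
\frac1N{\sum}'\sum_{\zeta\ne0}\int_{\T^3}J_{ij}^\zeta\big(f_{k+\zeta\be_i},\e^{2\pi\ii\zeta\cdot y}f_{k+\zeta\be_j}\big)\,w_{\vv/2}(y)\,\dd y\le CD.\label{B}
\end{gather}

\medskip\noindent\emph{Step 3: reduction to two particles.} For $n(k)\le m$ let
$$h_k:=\sigma_N\big(f_k\,\big|\,v_l,\ l\in\supp k\big)\prod_{l\in\supp k}1_{\{|v_l|\le V\}}.$$
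In particular $h_0=\mu(f)=0$. Given the velocities in $\supp k$, the other $N-n(k)\ge N/2$ velocities are uniform on a translated and dilated copy of $\Sigma_{N-n(k)}$. We apply \eqref{KAC} to them and use \eqref{A}. By Jensen's inequality and Lemma \ref{L3}$(a)$, the indicators cost at most $\delta_N\Psi(f)$ in total. Thus
\begin{equation}\label{FH}
\sum_{n(k)\le m}\|f_k-h_k\|^2\le CD.
\end{equation}

Let $n(k)\le m-1$, let $i<j$ lie outside $\supp k$, and let $\zeta\ne0$. For a complex number $z$ with $|z|=1$, put $\varphi:=h_{k+\zeta\be_i}$ and $\psi:=zh_{k+\zeta\be_j}$. We claim that
\begin{equation}\label{JC}
J_{ij}^\zeta(\varphi,\psi)\ge c\big(\|\varphi\|^2+\|\psi\|^2\big).
\end{equation}
Inserting $\chi_{ij}^{2V}$ into the first term of $J_{ij}^\zeta$ only decreases it. Both integrands then depend on at most $m+1$ velocities, and vanish unless all of these are bounded by $2V$. By Lemma \ref{L3}, we may pass to the Gaussian measure at the cost of a factor $2$.

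Now fix the velocities in $\supp k$. Then $\varphi$ is a function of $v_i$ and $\psi$ is a function of $v_j$, both supported in the ball of radius $V$. Hence
\begin{align*}
\|(1-\chi^{2V})(1-Q)(\varphi\oplus\psi)\|_\gamma^2&\le\|(1-\chi^{2V})(\varphi\oplus\psi)\|_\gamma^2\\
&\le2\gamma(|v|>V)\big(\|\varphi\|_\gamma^2+\|\psi\|_\gamma^2\big).
\end{align*}
So for large $N$, Lemma \ref{L4} holds for these functions with the inserted cutoff and half the constant. Integrating over the fixed velocities and using Lemma \ref{L3} once more, we obtain \eqref{JC}.

\medskip\noindent\emph{Step 4: summation.} Write $k^i:=k+\zeta\be_i$ and $k^j:=k+\zeta\be_j$. By \eqref{JC} and the upper bound on $J_{ij}^\zeta$,
\begin{align*}
\|f_{k^i}\|^2+\|f_{k^j}\|^2\le{}&C\int J_{ij}^\zeta\big(f_{k^i},\e^{2\pi\ii\zeta\cdot y}f_{k^j}\big)\,w_{\vv/2}(y)\,\dd y\\
&+C\|f_{k^i}-h_{k^i}\|^2+C\|f_{k^j}-h_{k^j}\|^2.
\end{align*}
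Multiply by $[(n(k)+1)(N-n(k)-1)]^{-1}$, which is at most $2/N$, and sum over all $k,i,j,\zeta$ as in \eqref{JC}. A coefficient of degree $n\in[1,m]$ occurs $n(N-n)$ times, so its total weight is $1$. By \eqref{B} and \eqref{FH},
$$\sum_{1\le n(k)\le m}\|f_k\|^2\le CD.$$
The coefficient $f_0$ is controlled by \eqref{FH}, and the degrees above $m$ by \eqref{DEG}. Hence $\|f\|^2\le CD$, and $(H4)$ holds.

\medskip
For very long times we use a cruder estimate. It loses a power of $N$ but tends to zero.

\begin{lem}\label{L5}
For all $t\ge0$, $\xi(t)\le CN^C(1+s)^{-1/8}$.
\end{lem}

\begin{proof}
Let $f\in\HH$ with $\Psi(f)\le1$, let $\tau\ge1$ and $\eta:=\tau^{-1/3}$, and fix $i<j$. Let $E=E_{ij}$ be the average over the collision sphere and over the shifts $(x_i,x_j)\mapsto(x_i+y,x_j-y)$. It sends $f_k$ to $Q_{ij}f_k$ if $k_i=k_j$, and to $0$ otherwise. Let $\pi_u:=U_{-u}Q_{ij}U_u$ and $\vartheta:=1_{\{|v_i-v_j|\ge\eta\}}$.

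The operator $\pi_u-E$ is an orthogonal projection which commutes with $\vartheta$. The computation in Step 1 above gives
$$\|\vartheta(\pi_u-E)(\pi_{u'}-E)\|\le1\wedge\frac1{\pi\eta|u-u'|}\le(\eta|u-u'|)^{-1/2}.$$
Write $[\,\cdot\,]$ for the average over $u\in[0,\tau]$. Expanding the square, we get
\begin{equation}\label{AV}
\big\|\vartheta\,[(\pi_u-E)F_u]\big\|\le C(\eta\tau)^{-1/4}\sup_u\|F_u\|
\end{equation}
for any continuous family $F_u\in L^2(\mu)$.

The functions $W_u:=w_\vv(x_i-x_j-u(v_i-v_j))$ are bounded by $N$. They satisfy $\pi_uW_u=W_u$ and $EW_u=1$, and multiplication by $W_u$ commutes with $\pi_u$. For $h:=f-Ef$ we have $|h|\le1$ and
$$h=(1-E)\big((1-[W_u])h\big)+[(\pi_u-E)(W_uh)]+[W_u(1-\pi_u)f].$$
Multiply this identity by $\vartheta$. Since $[W_u]-1=[(\pi_u-E)W_u]$, the first two terms have norm at most $CN(\eta\tau)^{-1/4}$ by \eqref{AV}. For the third term, \eqref{CV} and $(H)$ give
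$$\|\vartheta W_u(1-\pi_u)f\|^2\le CN^2\eta^{-1}\EE(U_uf).$$
Moreover $\mu(\vartheta=0)\le C\eta$, because a component of $v_i-v_j$ has a density bounded uniformly in $N$. Altogether,
$$\|f-E_{ij}f\|^2\le CN^2\big(\tau^{-1/3}+\tau^{1/3}[\EE(U_uf)]\big).$$

Every non-trivial character has $k_i\ne k_j$ for some pair, and \eqref{KAC} applies to $f_0$. So $\|f\|^2\le C\sum_{i<j}\|f-E_{ij}f\|^2$, and Lemma \ref{L2} yields
$$\|f\|^2\le CN^C\Big(\tau^{-1/3}+\tau^{4/3}(\alpha+\alpha^{-1})\big(\|f\|^2-\|P_\tau f\|^2\big)\Big).$$
For $t\ge\tau$ there is an integer $0\le l<\lfloor t/\tau\rfloor$ with $\|P_{l\tau}f\|^2-\|P_{(l+1)\tau}f\|^2\le2\tau/t$. Applying the last inequality to $P_{l\tau}f$, we find
$$\|P_tf\|^2\le CN^C\big(\tau^{-1/3}+\tau^{7/3}/s\big).$$
For $s\ge1$ take $\tau=s^{3/8}$. For $s<1$ the assertion is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(1) By Theorem \ref{T2} and $\alpha\le N$,
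$$\Var_\mu(P_tf)\le2\e^{-cs}\Var_\mu(f)+\delta_N\|f\|_\osc^2.$$
By Lemma \ref{L5}, we may replace $\delta_N$ by its minimum with $CN^C(1+s)^{-1/8}$. Since $a\wedge b\le a^{1/9}b^{8/9}$, this proves \eqref{MAIN}.

(2) Superscripts will denote components in $\R^3$. If $\alpha\le1$, take $f:=\operatorname{sgn}v_1^{(1)}$. Then $Af=0$, and hence
$$\Big|\frac{\dd}{\dd t}\langle P_tf,f\rangle\Big|\le\alpha\,\mu(|Sf|)\le2\alpha\,\mu(\beta_1)\le C\alpha.$$
So $\langle P_tf,f\rangle\ge\frac12$ for $t\le c/\alpha$.

If $1\le\alpha\le N^{2/7}$, take $f:=\cos(2\pi x_1^{(1)})$. Then $Sf=0$ and
$$\frac{\dd}{\dd t}\langle P_tf,f\rangle=2\pi\big\langle P_tf,\ v_1^{(1)}\sin(2\pi x_1^{(1)})\big\rangle.$$
Let $\phi:=\frac1N\sum_{j\ne1}w_{\vv/2}(x_1-x_j)(v_1^{(1)}-v_j^{(1)})$. Its average over $x$ is $v_1^{(1)}$, and the weights are pairwise independent. Thus $\|\phi-v_1^{(1)}\|^2\le C/(N\vv^3)\le CN^{-4/7}$. Since $Q_{1j}(v_1-v_j)=0$, the Cauchy--Schwarz inequality gives
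$$\big|\big\langle h,\phi\sin(2\pi x_1^{(1)})\big\rangle\big|\le C\EE_\loc(h)^{1/2},\quad h\in\HH.$$
Together with \eqref{MIC} and \eqref{EN}, this implies
$$\Big|\langle P_tf,f\rangle-\frac12\Big|\le C\int_0^t\big(\EE(P_uf)^{1/2}+N^{-2/7}\big)\,\dd u\le C\sqrt{t/\alpha}+Ct/\alpha.$$
So $\langle P_tf,f\rangle\ge\frac14$ for $t\le c\alpha$. In both cases $\mu(f)=0$ and $|f|\le1$, and (2) follows.

(3) We use motion which avoids collisions for a long time, as is done for linear transport in \cite{BS}. Divide the particles into two non-empty groups. Choose $v^*\in\Sigma_N$ constant on each group and parallel to the first axis. Choose $x^*\in X_N$ such that the groups lie in two planes $\{x^{(2)}=b\}$ and $\{x^{(2)}=b+\frac12\}$; a common translation makes the sum of the positions zero. Let
$$G_t:=\Big\{\max_i|x_i-x_i^*|\le\frac1{20},\ \ |v-v^*|\le\frac1{20(1+t)}\Big\}.$$
A collision inside a group is an isometry which fixes $v^*$, so it preserves $|v-v^*|$. Start in $G_t$. Up to time $t$, as long as the groups have not collided with each other, the second component of each position moves by at most $\frac1{20}$. The groups then stay at distance at least $\frac3{10}>\vv$, so no such collision occurs.

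Thus $f:=1_{\{|v-v^*|\le1\}}$ satisfies $P_tf=1$ on $G_t$, while $\mu(f)\le\frac12$. Since $\dim\Sigma_N=3N-4$, we conclude that $\xi(t)\ge\frac14\mu(G_t)\ge c(N)(1+t)^{-(3N-4)}$.
\end{proof}

\begin{proof}[Proof of Example 1.1]
(A) The map $v\mapsto-v$ conjugates $P_t$ to its adjoint $P_t^*$, so \eqref{MAIN} holds for $P_t^*$. The initial density $h$ satisfies $\Var_\mu(h)\le1/p$ and $\|h\|_\osc\le1/p$. It remains to use $\mu(|P_t^*h-1|)^2\le\Var_\mu(P_t^*h)$.

(B) Let $\bar\varphi(v):=\int\varphi(x,v)\,\dd x$. Then $\Var_\mu(Z_\varphi-Z_{\bar\varphi})\le4$ by the pairwise independence of the positions, and $\Var_\mu(Z_{\bar\varphi})\le C$ by \eqref{KAC}. The same holds for $\psi$. Since $\|Z_\psi\|_\osc\le2\sqrt N$, the claim follows from \eqref{MAIN} and the Cauchy--Schwarz inequality.
\end{proof}

\end{document}
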